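\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumitem}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Bog}{Bog}
\DeclareMathOperator{\adj}{adj}
\newcommand{\R}{\mathbb R}
\newcommand{\DD}{\mathbb D}
\newcommand{\B}{\mathbf B}
\newcommand{\sA}{\mathsf A}
\newcommand{\sj}{\mathsf j}
\newcommand{\sa}{\mathsf a}
\newcommand{\sF}{\mathscr F}
\newcommand{\sS}{\mathscr S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
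\newcommand{\dd}{\,\mathrm d}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}

\begin{document}

\title[FSI with elastic bulk solids]{Global well-posedness and absence of collisions in fluid-structure interaction: elastic bulk solids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study finitely many elastic bodies undergoing large deformations in a two-dimensional container filled with a Navier--Stokes fluid. The elastic energy may be non-convex and includes the second strain gradient. For compatible data of arbitrary size we construct a unique strong solution. We prove that the bodies do not reach the wall in finite time, even if they are perfectly elastic. The solution can only end at a contact of solid with solid.

Any positive amount of Kelvin--Voigt viscosity excludes such contacts too, so that the solution is global. The proof combines an estimate for the acceleration of the coupled system with a lubrication estimate for a frequency-truncated test function.
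\end{abstract}

\maketitle

\section{Introduction}

A rigid disc in a viscous incompressible fluid with no-slip boundary conditions cannot hit a wall in finite time. It is a basic question whether the same holds for a deformable body. The answer also decides how long solutions exist, because the geometry degenerates at a collision. We address this question for \emph{bulk} solids, which have the dimension of the fluid and are free to translate, rotate and deform. Two classes of materials are considered.
\begin{itemize}
\item \textbf{Visco-elastic solids.} The stress contains a frame-indifferent Kelvin--Voigt term. The velocity gradient is then controlled in both phases.
\item \textbf{Perfectly elastic solids.} Only the fluid dissipates energy. It controls the solid velocity on the interface, but not in the interior of the bodies.
\end{itemize}
As in the theory of weak solutions for large deformations, the material is non-simple, that is, its energy involves higher deformation gradients. We use a quadratic term in the third gradient, as in Mindlin's second strain gradient theory \cite{Mi}. This is the lowest integer order at which a quadratic term bounds the strain pointwise in two dimensions.

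\subsection{Bibliographical review}\leavevmode

\textbf{Rigid bodies.} The absence of collisions in the plane goes back to Hesla \cite{He} and Hillairet \cite{Hi}. It depends on the regularity of the body, and collisions can occur below the class $C^{1,1/2}$, see \cite{GVH}.

\textbf{Thin structures.} Grandmont and Hillairet \cite{GH} proved global existence without contact for a visco-elastic beam that moves vertically above a flat wall. For perfectly elastic beams and shells, strong solutions up to geometric degeneracy are due to Schwarzacher and Su \cite{SS} and to Breit, Mensah, Schwarzacher and Su \cite{BMSS}. Their tool is an $L^\infty_t$-estimate for the acceleration. Recently, Liu \cite{Liu} excluded contact for the perfectly elastic beam by regularising the test function of \cite{GH}. Conditional no-contact results are given in \cite{BR,BKLM}. In all these works the displacement is a scalar function on the interface.

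\textbf{Bulk solids.} Strong solutions are known for short times \cite{CS1,CS2,RV}, and globally for small data, see for instance \cite{KO}. For large data, weak solutions for regularised or non-simple visco-elastic solids exist until the first collision \cite{Bo,BKS}. In \cite{KMT} they are continued through possible contacts for a compressible fluid. Whether collisions occur is described as open in the introduction of \cite{GH}. Reduced models and simulations suggest a rebound without contact \cite{GSST}. We know of no earlier no-collision theorem for a bulk elastic solid with large data, and of no global well-posedness result for such data.

\subsection{The system of PDEs}
The container $\Omega\subset\R^2$ is a smooth bounded domain. The reference solid $S\subset\R^2$ is a finite union of smooth, bounded, simply connected domains with disjoint closures. A deformation $\eta:S\to\Omega$ leaves the fluid domain $\Omega_\eta=\Omega\setminus\eta(\overline S)$ and has the energy
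\[
E(\eta)=\int_S W(\nabla\eta)+\frac\kappa2|\nabla^3\eta|^2,\qquad \kappa>0.
\]
The function $W$ is smooth on matrices with positive determinant, and
\begin{equation}\label{eq:W}
W(F)\ge c\,(\det F)^{-m}\quad\text{for some }c>0,\ m>2.
\end{equation}
Let $\gamma\ge0$ and $e_\eta(\varphi)=\nabla\eta^\intercal\nabla\varphi+\nabla\varphi^\intercal\nabla\eta$. The deformation $\eta$, the fluid velocity $u$ and the pressure $\pi$ solve
\begin{equation}\label{eq:sys}
\left\{\begin{aligned}
&\eta_{tt}-\Div\big(W'(\nabla\eta)+2\gamma\nabla\eta\,e_\eta(\eta_t)\big)-\kappa\Delta^3\eta=f&&\text{in }S,\\
&u_t+u\cdot\nabla u-\Delta u+\nabla\pi=0,\qquad\Div u=0&&\text{in }\Omega_\eta,\\
&u\circ\eta=\eta_t\ \text{ on }\partial S,\qquad u=0\ \text{ on }\partial\Omega,\\
&(\eta,\eta_t,u)(0)=(\eta_0,\eta_1,u_0).
\end{aligned}\right.
\end{equation}
On $\partial S$ the tractions balance and the hyperstress satisfies its natural boundary conditions. Both requirements are contained in the formulation \eqref{eq:weak} below. The force $f$ is arbitrary and may push the bodies against the wall or against each other. The following is a short form of Theorems \ref{thm:A} and \ref{thm:B}.

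\begin{theorem}
Let the data be compatible and of arbitrary size.
\begin{enumerate}[label={\rm(\alph*)}]
\item \emph{(No collision with the wall)} For every $\gamma\ge0$ there is a unique strong solution. It does not reach $\partial\Omega$ in finite time, and it exists until a possible contact of solid with solid.
\item \emph{(Global strong solution)} If $\gamma>0$, no contact of any kind occurs and the solution exists on $[0,\infty)$.
\end{enumerate}
\end{theorem}

For $\gamma=0$ we do not exclude solid-solid contact in general. We do so for one convex body with large $\kappa$.

\subsection{Strategy of the proof}
\begin{enumerate}[label=\arabic*)]
\item We use the key idea of \cite{SS,BMSS}. The system is written on a fixed geometry, differentiated in time and tested by the acceleration, corrected so as to satisfy the constraints. The resulting estimate needs no damping in the solid. For unrestricted displacements one term is critical and costs a logarithm, which Gr\"onwall's argument tolerates. Hence the lifespan depends only on the energy and the geometry.
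\item Near a possible contact the fluid fills a gap of height $h$ between two graphs. Following \cite{GH}, we choose a test function whose flux through the gap is a multiple of $\partial_xh$. The viscous term then produces the time derivative of an integral of $1/h$. Since the boundaries slide and stretch, this integral has to be weighted by the densities of material points on both of them.
\item On the solid this test function is essentially a second tangential derivative of $\eta$, which is too rough for the inertial term. The idea of smoothing it at a scale tied to the gap is due to Liu \cite{Liu}. We truncate the trace of $\eta$ at the frequency $N\approx(\min h)^{-1/2}$ and its coefficient at the frequency $N^{1/2}$. The result is extended to the solid by an operator that hides the undamped interior waves from the elastic work. All errors are then of the size of the weighted integral, up to a logarithm, and a dyadic argument concludes.
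\end{enumerate}

\section{Preliminaries \& main results}

\subsection{Conventions}
The densities and the fluid viscosity are set to $1$. Other positive values only change constants. We write $A\lesssim B$ if $A\le CB$ and specify the dependencies of $C$ in each section. Further, $\DD u$ is the symmetric gradient, $a\wedge b=a_1b_2-a_2b_1$, and $\|\cdot\|$ is the $L^2$-norm. The arclength on the positively oriented boundary $\partial S$ is $\sigma$, and $X=\eta|_{\partial S}$. For a function of $\sigma$ or of $x$, a prime is the derivative in that variable. On each component of $\partial S$ we use Fourier series, and $|\partial|^s$ is the multiplier $|k|^s$.

On a planar Lipschitz domain $\cO$, on an interval or circle $I$, and for $2\le p<\infty$, we have
\begin{gather}
\|V\|_{L^4(\cO)}+\|V\|_{L^2(\partial\cO)}\lesssim\|V\|^{1/2}\|V\|_{H^1}^{1/2},\label{eq:lady}\\
\|V\|_{L^p(\cO)}\lesssim\sqrt p\,\|V\|_{H^1(\cO)},\qquad\|g\|_{L^p(I)}\lesssim\sqrt p\,\|g\|_{H^{1/2}(I)}.\label{eq:sqrtp}
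\end{gather}
The Cauchy--Schwarz inequality for Fourier series gives two one-dimensional inequalities of Brezis--Gallou\"et and Brezis--Wainger type \cite{BG,BW}. For $N\ge2$,
\begin{gather}
\|g\|_{L^\infty}\le\sum_k|\hat g_k|\lesssim(\log N)^{1/2}\big(\|g\|_{H^{1/2}}+N^{-1}\|g\|_{H^{3/2}}\big),\label{eq:BG}\\
|g(x)-g(\tilde x)|\lesssim\|g\|_{H^{3/2}}|x-\tilde x|\log^{1/2}\big(\mathrm e+|x-\tilde x|^{-1}\big).\label{eq:BW}
\end{gather}
We use the standard product and composition estimates in Sobolev spaces. In one dimension, $H^{3/2}$ multiplies $H^s$ for $|s|\le3/2$. Diffeomorphisms of class $H^{5/2}$ have inverses of that class and act boundedly on $H^s$ for $0\le s\le5/2$, cf.~\cite{IKT}. In two dimensions, $H^{5/4}$ embeds in $L^\infty$ and multiplies $H^1$.

\subsection{Function spaces on variable domains}
The admissible deformations and the corresponding test pairs are
\begin{align*}
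\mathcal A&=\{\eta\in H^3(S):\ \eta\text{ is injective and }\det\nabla\eta>0\text{ on }\overline S,\ \eta(\overline S)\subset\Omega\},\\
\mathcal T_\eta&=\{(\varphi,w)\in H^3(S)\times H^1(\Omega_\eta):\ \Div w=0,\ w|_{\partial\Omega}=0,\ w\circ\eta=\varphi\text{ on }\partial S\}.
\end{align*}
For $\eta\in\mathcal A$ the domain $\Omega_\eta$ is connected. The form
\[
\sA(\varphi,\tilde\varphi)=\int_{\partial S}\tilde\varphi\wedge\varphi'\dd\sigma
\]
is symmetric and bounded on $H^{1/2}(\partial S)$. The number $\sA(\eta,\varphi)$ is the flux of $\varphi$ through the interface, and it vanishes for $(\varphi,w)\in\mathcal T_\eta$. Also $\sA(\eta,\eta)=2|\eta(S)|$.

\begin{lemma}[Hanzawa transform]\label{lem:chart}
Let $\eta^*\in\mathcal A$. There are $\varepsilon>0$, a smooth domain $\Omega_0$ with boundary $\partial\Omega\cup Y^0(\partial S)$, and a linear operator $\sF$ with the following properties.
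\begin{enumerate}[label={\rm(\alph*)}]
\item $\sF:H^s(\partial S)\to H^{s+1/2}(\Omega_0)$ is bounded for $s\ge0$. Moreover, $(\sF\xi)\circ Y^0=\xi$, and $\sF\xi=0$ near $\partial\Omega$.
\item If $\eta\in H^3(S)$ and $\|\eta-\eta^*\|_{C^1}\le\varepsilon$, then $\eta\in\mathcal A$ and $\sA(\eta,\eta^*)\ge|\eta^*(S)|$. The map $\Phi=\mathrm{id}+\sF(X-Y^0)$ is a diffeomorphism from $\Omega_0$ onto $\Omega_\eta$ with $|\nabla\Phi-\mathbb I|\le\frac12$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\nu$ be a smooth field close to the normal of $X^*=\eta^*|_{\partial S}$. There is $r_0>0$ such that $(\sigma,r)\mapsto Y^0(\sigma)+r\nu(\sigma)$ maps $\partial S\times[-r_0,r_0]$ into $\Omega$ and is bi-Lipschitz, uniformly for all $Y^0$ close to $X^*$ in $C^1$. For smooth $Y^0$ and a cut-off $\chi_0\in C_c^\infty(-r_0,r_0)$ with $\chi_0(0)=1$ put
\[
\sF\xi\big(Y^0(\sigma)+r\nu(\sigma)\big)=\chi_0(r)\big(\mathrm e^{r^2\partial_\sigma^2}\xi\big)(\sigma),
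\]
and extend by zero. Plancherel's theorem gives (a). Moreover, $\|\sF\xi\|_{C^1}\le C\|\xi\|_{C^1}$ with $C$ independent of $Y^0$. Choosing $Y^0$ close to $X^*$ and $\varepsilon$ small, we get $|\nabla\Phi-\mathbb I|\le\frac12$ on $\R^2$. Thus $\Phi$ is a diffeomorphism of the plane which takes $Y^0$ to $X$. The other claims in (b) are open conditions in $C^1$.
\end{proof}

We call this neighbourhood of $\eta^*$ a \emph{chart} and write $\sF\varphi$ for $\sF(\varphi|_{\partial S})$. For $(\varphi,w)\in\mathcal T_\eta$ we have Korn's inequality
\begin{equation}\label{eq:korn}
\|w\|_{H^1}^2+\gamma\|\varphi\|_{H^1}^2\lesssim\|\DD w\|^2+\gamma\|e_\eta(\varphi)\|^2 .
\end{equation}
If $\gamma>0$, we glue $w$ and $\varphi\circ\eta^{-1}$ to a field in $H^1_0(\Omega)$ and apply Korn's first inequality. The constant then depends only on $\Omega$, $\gamma$ and bounds for $\nabla\eta$ and $(\nabla\eta)^{-1}$. If $\gamma=0$, we use Korn's inequality in $\Omega_\eta$. The constant is then uniform on $H^3$-bounded subsets of a chart, by compactness in $C^1$.

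In a chart, set $J=\det\nabla\Phi$ and $\B=\adj\nabla\Phi=J(\nabla\Phi)^{-1}$. The matrix $\B$ is affine in $\eta$. The bilinear expression
\[
\sj(V,\tilde V)=\Div\big((\adj\nabla V)\tilde V\big)
\]
is symmetric and satisfies $|\sj(V,\tilde V)|\lesssim|\nabla V||\nabla\tilde V|$. Moreover, $\sj(\Phi,w\circ\Phi)=J(\Div w)\circ\Phi$.

Let $\Bog g\in H^1_0(\Omega_0)$ be the velocity of the homogeneous Stokes problem whose divergence is $g$ minus its mean. By duality with the $H^2$-regularity of the Stokes problem,
\begin{equation}\label{eq:bog}
\|\Bog g\|_{H^1}\lesssim\|g\|,\qquad\|\Bog g\|\lesssim\|g\|_{(H^1)'}.
\end{equation}
Let $\mathcal Z$ be the space of solenoidal fields in $H^1_0(\Omega_0)$. For $(\varphi,z)\in H^3(S)\times\mathcal Z$ define
\begin{equation}\label{eq:U}
\cU_\eta(\varphi,z)=\sF\varphi+\B^{-1}\big(z-\Bog\sj(\Phi,\sF\varphi)\big).
\end{equation}
The integral of $\sj(\Phi,\sF\varphi)$ equals $-\sA(\eta,\varphi)$. Hence $\mathcal T_\eta$ consists exactly of the pairs $(\varphi,\cU_\eta(\varphi,z)\circ\Phi^{-1})$ with $\sA(\eta,\varphi)=0$. On $H^3$-bounded subsets of the chart,
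\[
\|\cU_\eta(\varphi,z)\|_{H^1}\approx\|\varphi\|_{H^{1/2}(\partial S)}+\|z\|_{H^1}.
\]

\subsection{The main results}
We assume throughout that $f\in C^1([0,\infty);L^2(S))$. For $(\varphi,w)\in\mathcal T_\eta$ put
\[
\ell_{\eta,\eta_t,u}(\varphi,w)=E'(\eta)\varphi+\gamma\int_Se_\eta(\eta_t):e_\eta(\varphi)+\int_{\Omega_\eta}2\DD u:\DD w+(u\cdot\nabla u)\cdot w .
\]

\begin{definition}[Strong solution]\label{def:strong}
A pair $(\eta,u)$ is a strong solution on $[0,T]$ if $\eta(t)\in\mathcal A$ for all $t$,
\begin{gather*}
\eta\in W^{1,\infty}(0,T;H^3(S))\cap W^{2,\infty}(0,T;L^2(S)),\qquad X\in H^2(0,T;H^{1/2}(\partial S)),\\
u\in L^\infty(0,T;H^1(\Omega_\eta)),\qquad u_t\in L^\infty(0,T;L^2(\Omega_\eta)),
\end{gather*}
the initial values are attained, and for a.e.\ $t$ we have $(\eta_t,u)\in\mathcal T_\eta$ and
\begin{equation}\label{eq:weak}
\int_S\eta_{tt}\cdot\varphi+\int_{\Omega_\eta}u_t\cdot w+\ell_{\eta,\eta_t,u}(\varphi,w)=\int_Sf\cdot\varphi\qquad\text{for all }(\varphi,w)\in\mathcal T_\eta .
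\end{equation}
The data are \emph{compatible} if $\eta_0\in\mathcal A$, $(\eta_1,u_0)\in\mathcal T_{\eta_0}$ and, for some constant $C$,
\begin{equation}\label{eq:comp}
|\ell_{\eta_0,\eta_1,u_0}(\varphi,w)|\le C(\|\varphi\|+\|w\|)\qquad\text{for all }(\varphi,w)\in\mathcal T_{\eta_0}.
\end{equation}
\end{definition}

Condition \eqref{eq:comp} says that the initial acceleration is square integrable. By \eqref{eq:weak}, every strong solution satisfies it at almost every time. It holds, for example, if $\eta_0=\mathrm{id}$, $W'(\mathbb I)=0$, and the initial velocity is a smooth solenoidal field in $\Omega$ which vanishes on $\partial\Omega$ and is rigid in a neighbourhood of each body.

\begin{theorem}\label{thm:A}
Let $\gamma\ge0$ and let the data be compatible. There are $T_{\max}\in(0,\infty]$ and a unique strong solution on every compact subinterval of $[0,T_{\max})$. For every finite $T\le T_{\max}$,
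\[
\inf_{0\le t<T}\operatorname{dist}\big(\eta(t,\overline S),\partial\Omega\big)>0 .
\]
If $T_{\max}<\infty$, then $\eta(t)$ converges in $C^1(\overline S)$ as $t\to T_{\max}$, and the limit takes the same value at two different points of $\partial S$.
\end{theorem}

\begin{theorem}\label{thm:B}
In Theorem \ref{thm:A} we have $T_{\max}=\infty$ in each of the following cases.
\begin{enumerate}[label={\rm(\alph*)}]
\item $\gamma>0$.
\item $\gamma=0$, $S$ is convex, $\eta_0$ is affine, $f$ is independent of time, and $\kappa\ge\kappa_0$. Here $\kappa_0$ depends only on $S$, $\Omega$, $W$, $\|f\|$ and the initial energy.
\end{enumerate}
\end{theorem}

In (b) the strains need not be small, since $\kappa$ does not penalise affine or quadratic deformations.

Testing \eqref{eq:weak} by $(\eta_t,u)$ gives the energy identity
\begin{equation}\label{eq:energy}
\ddt\Big(\tfrac12\|\eta_t\|^2+\tfrac12\|u\|^2+E(\eta)\Big)+2\|\DD u\|^2+\gamma\|e_\eta(\eta_t)\|^2=\int_Sf\cdot\eta_t .
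\end{equation}
As $\eta(S)\subset\Omega$, the energy bounds $\|\eta\|_{H^3}$. It also bounds $\det\nabla\eta$ from below, by the argument of Healey and Kr\"omer \cite{HK}. Indeed, $\det\nabla\eta$ is bounded in $C^{0,\alpha}$ for some $\alpha\in(2/m,1)$, so a very small value would make the integral of \eqref{eq:W} large. Finally, interpolation gives
\begin{equation}\label{eq:holder}
\|\eta(t)-\eta(s)\|_{C^1}\lesssim\|\eta(t)-\eta(s)\|_{H^{5/2}}\lesssim|t-s|^{1/6},
\end{equation}
with a constant depending only on the energy.

\subsection{An extension to the solid}
The next lemma expresses the leading part of the elastic work by the trace of $\eta$.

\begin{lemma}\label{lem:ext}
There are $c_0>0$ and a linear operator $\sS$ with $(\sS\xi)|_{\partial S}=\xi$ such that
\[
\|\sS\xi\|_{H^l(S)}\lesssim\|\xi\|_{H^{l-1/2}(\partial S)},\qquad l=0,\dots,3,
\]
and, for all $\eta\in H^3(S)$ and $\xi\in H^{5/2}(\partial S)$,
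\[
\Big|\int_S\nabla^3\eta:\nabla^3\sS\xi-c_0\langle|\partial|^5X,\xi\rangle\Big|\lesssim\|\eta\|_{H^3}\|\xi\|_{H^{3/2}} .
\]
\end{lemma}

\begin{proof}
On $H^3(0,\infty)$ consider $\mathsf b(g,\tilde g)=\sum_{j=0}^3\binom3j\int_0^\infty g^{(j)}\tilde g^{(j)}$. Let $\mathsf g$ minimise $\mathsf b(g,g)$ under the condition $g(0)=1$. It solves $(1-\partial_r^2)^3\mathsf g=0$, so it is a polynomial times $\mathrm e^{-r}$. Moreover, $\mathsf b(g,\mathsf g)=c_0g(0)$ for all $g$, where $c_0=\mathsf b(\mathsf g,\mathsf g)$.

In boundary normal coordinates $(\sigma,r)$, with a cut-off $\chi_0$ equal to one near $r=0$, set
\[
\sS\xi=\chi_0(r)v,\qquad v=\sum_k\hat\xi_k\mathrm e^{\mathrm ik\sigma}\mathsf g(|k|r).
\]
Plancherel's theorem gives the stated bounds, and also $\|r\nabla^3\sS\xi\|\lesssim\|\xi\|_{H^{3/2}}$. Scaling each mode shows that
\[
\sum_{j=0}^3\binom3j\iint\partial_\sigma^{3-j}\partial_r^j(\chi_0\eta)\cdot\partial_\sigma^{3-j}\partial_r^jv\dd\sigma\dd r=c_0\langle|\partial|^5X,\xi\rangle .
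\]
The metric is flat up to $O(r)$. Hence the left-hand side differs from $\int_S\nabla^3\eta:\nabla^3\sS\xi$ by integrals of
\[
r\,\partial^3\eta\,\partial^3v,\qquad\partial^{\le3}\eta\,\partial^{\le2}v,\qquad\partial^{\le2}\eta\,\partial^3v
\]
with smooth coefficients of bounded support. The first two types obey the claimed bound. In the third we integrate by parts once. The boundary term pairs $\partial^{\le2}\eta\in H^{1/2}(\partial S)$ with $\partial^2v|_{r=0}$, whose $H^{-1/2}$-norm is $\lesssim\|\xi\|_{H^{3/2}}$.
\end{proof}

\section{Strong solutions up to contact}

In this section we prove uniqueness and the following existence result. Its point is that $T_0$ depends neither on $\|\eta_1\|_{H^3}$ nor on the constant in \eqref{eq:comp}.

\begin{proposition}\label{prop:exist}
Let $\eta^*\in\mathcal A$ and $K,T>0$, and let $\varepsilon$ be as in Lemma \ref{lem:chart}. There is $T_0>0$ with the following property. For all compatible data at a time $t_0\in[0,T]$ with energy at most $K$ and $\|\eta_0-\eta^*\|_{C^1}\le\varepsilon/2$, a strong solution exists on $[t_0,t_0+T_0]$.
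\end{proposition}

Until the end of Section \ref{sec:acc}, implicit constants depend only on the chart, $K$, $T$, $f$ and the material.

\subsection{Galerkin approximation}
Put
\[
U=u\circ\Phi,\qquad b=\Phi_t=\sF\eta_t,\qquad R=\B(U-b).
\]
Let $\sa(U,V)=2\int_{\Omega_\eta}\DD(U\circ\Phi^{-1}):\DD(V\circ\Phi^{-1})$, which we regard as an integral over $\Omega_0$ with coefficients depending smoothly on $\nabla\Phi$. Define
\[
\cR[\varphi,V]=\int_S(\eta_{tt}-f)\cdot\varphi+E'(\eta)\varphi+\gamma\int_Se_\eta(\eta_t):e_\eta(\varphi)+\int_{\Omega_0}(JU_t+\nabla U\,R)\cdot V+\sa(U,V).
\]
With a Lagrange multiplier $\lambda(t)$, the problem reads
\begin{equation}\label{eq:gal}
U=\cU_\eta(\eta_t,z),\qquad\sA(\eta,\eta_t)=0,\qquad\cR[\tilde\varphi,\cU_\eta(\tilde\varphi,\tilde z)]=\lambda\,\sA(\eta,\tilde\varphi)
\end{equation}
for all $(\tilde\varphi,\tilde z)\in H^3(S)\times\mathcal Z$.

Write $u_0\circ\Phi=\cU_{\eta_0}(\eta_1,z_0)$. Choose increasing finite-dimensional spaces $\mathcal X_n\subset H^3(S)$ and $\mathcal Z_n\subset\mathcal Z$ with dense unions, such that $\eta^*,\eta_0,\eta_1\in\mathcal X_n$ and $z_0\in\mathcal Z_n$. We solve \eqref{eq:gal} with unknowns and test functions in $\mathcal X_n\times\mathcal Z_n$ and with the exact initial data. The constraint is imposed in the differentiated form
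\[
\sA(\eta,\eta_{tt})=-\sA(\eta_t,\eta_t).
\]
The mass matrix is positive definite and $\sA(\eta,\eta^*)\ne0$. We can therefore solve for $(\eta_{tt},z_t,\lambda)$ and obtain an ODE with $C^1$ right-hand side.

We have $R=0$ on $\partial\Omega_0$ and $\Div R=-J_t$, so the approximations satisfy \eqref{eq:energy}. By \eqref{eq:holder} they exist and stay in the chart on an interval $[t_0,t_0+T_0]$, with $T_0$ as in the proposition. We drop the index $n$.

\subsection{The acceleration estimate}\label{sec:acc}
The pair $(\eta_{tt},U_t)$ is not an admissible test pair. We correct it by setting
\[
\theta=\frac{\sA(\eta_t,\eta_t)}{\sA(\eta,\eta^*)},\qquad\varphi=\eta_{tt}+\theta\eta^*,\qquad V=\cU_\eta(\varphi,z_t),\qquad G=U_t-V.
\]
Then $\sA(\eta,\varphi)=0$. We also write $U^*=\cU_\eta(\eta^*,0)$ and
\begin{gather*}
a^2=1+\|U\|_{H^1}^2+\gamma\|\eta_t\|_{H^1}^2,\qquad\cE=3+\kappa\|\nabla^3\eta_t\|^2+\|\varphi\|^2+\int_{\Omega_0}J|V|^2,\\
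\cD=\|V\|_{H^1}^2+\gamma\|\varphi\|_{H^1}^2+a^2\cE,\qquad P=(\cE\cD)^{1/4}.
\end{gather*}
By \eqref{eq:energy} and \eqref{eq:korn} we have $\int a^2\dd t\lesssim1$.

\begin{proposition}\label{prop:acc}
There are $c,C>0$, independent of $n$, such that $\ddt\cE+c\,\cD\le Ca^2\cE\log\cE$.
\end{proposition}

\begin{proof}
\textbf{Step 1: Basic bounds.} As $\|\eta_t\|\lesssim1$, interpolation gives $\|\eta_t\|_{H^s}\lesssim\cE^{s/6}$ for $0\le s\le3$. We use that $\eta_t$ and $U$ have the same trace, together with \eqref{eq:lady} and $H^{1/2}(\Omega_0)\subset L^4(\Omega_0)$. This yields
\begin{equation}\label{eq:b}
\begin{gathered}
\|b\|_{H^1}\lesssim a,\qquad\|U\|_{L^4}+\|b\|_{L^4}\lesssim a^{1/2},\qquad|\theta|\lesssim a\min\{a,\cE^{1/6}\},\\
\|\nabla b\|_{L^4}\lesssim\cE^{1/4},\qquad\|\nabla b\|_{H^{5/4}}+\|\nabla\eta_t\|_{L^\infty}\lesssim\cE^{3/8}.
\end{gathered}
\end{equation}
For a fixed pair $\tilde v=(\tilde\varphi,\tilde z)$, the time derivative of $\cU_\eta\tilde v$ is
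\begin{equation}\label{eq:Udot}
\dot\cU\tilde v=-\B^{-1}\big[\B_t(\cU_\eta\tilde v-\sF\tilde\varphi)+\Bog\sj(b,\sF\tilde\varphi)\big],\qquad\B_t=\adj\nabla b .
\end{equation}
It follows that
\begin{equation}\label{eq:Udot1}
\|\dot\cU\tilde v\|_{H^1}\lesssim\cE^{3/8}\|\cU_\eta\tilde v\|_{H^1}.
\end{equation}
We have $G=G_0-\theta U^*$ with $G_0=\dot\cU(\eta_t,z)$. Since $L^{4/3}\subset(H^1)'$, we deduce from \eqref{eq:bog} and \eqref{eq:b}--\eqref{eq:Udot1} that
\begin{equation}\label{eq:G}
\|G_0\|+\|G\|\lesssim a\cE^{1/4},\qquad\|G_0\|_{H^1}+\|G\|_{H^1}\lesssim a\cE^{3/8}.
\end{equation}
Now test \eqref{eq:gal} by $(\eta_t,z)$. The convective term equals $\frac12\int J_t|U|^2$, and we get $a^2\lesssim\cE^{1/2}+a\cE^{1/4}$. Hence
\begin{equation}\label{eq:a}
a\lesssim\cE^{1/4}.
\end{equation}
With $b_t=\sF\varphi-\theta\sF\eta^*$ and \eqref{eq:lady} we obtain
\begin{equation}\label{eq:P}
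\begin{gathered}
\|\eta_{tt}\|+\|U_t\|\lesssim\cE^{1/2},\qquad\|U_t\|_{H^1}+\|b_t\|_{H^1}\lesssim\cD^{1/2},\qquad|\theta_t|\lesssim a\cD^{1/2},\\
\|V\|_{L^4}+\|U_t\|_{L^4}+\|G_0\|_{L^4}+\|\sF\varphi\|_{L^4}+\|b_t\|_{L^4}\lesssim P .
\end{gathered}
\end{equation}
Testing \eqref{eq:gal} by $(\eta^*,0)$ gives $|\lambda|\lesssim\cE^{1/2}+a^{3/2}\lesssim\cE^{1/2}$.

\textbf{Step 2: Remainder fields.} Call a field $H$ a \emph{remainder} if $H=H_1+H_2$ with
\[
\|H_1\|_{L^{4/3}}\lesssim aP+a^{1/2}\cD^{1/2},\qquad\|H_2\|\lesssim a\cD^{1/2}(\log\cE)^{1/2}.
\]
By \eqref{eq:P} and Young's inequality, every remainder satisfies, for all $\delta>0$,
\begin{equation}\label{eq:rem}
\int|H|\big(|V|+|U_t|\big)\le\delta\cD+C_\delta a^2\cE\log\cE .
\end{equation}
The critical field is $\Bog\sj(b,\tilde V)$ with $\|\tilde V\|_{H^1}\lesssim\cD^{1/2}$. By \eqref{eq:bog}, \eqref{eq:sqrtp} and interpolation of $\nabla b$ between $L^2$ and $L^\infty$,
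\[
\|\Bog\sj(b,\tilde V)\|\lesssim\sqrt p\,\|\nabla b\|_{L^{2p/(p-2)}}\|\nabla\tilde V\|\lesssim\sqrt p\,a\,\cE^{1/p}\cD^{1/2}.
\]
The choice $p=2+\log\cE$ shows that this field is a remainder. By \eqref{eq:Udot}, so is $\Gamma=\dot\cU(\varphi,z_t)$.

Differentiating the identity $\B G_0=-\B_t(U-b)-\Bog\sj(b,b)$ gives
\[
\B\,\partial_tG_0=-\B_tG_0-(\adj\nabla b_t)(U-b)-\B_t(U_t-b_t)-2\Bog\sj(b,b_t).
\]
Each term is a remainder by \eqref{eq:b} and \eqref{eq:P}. Also $\|\partial_t(\theta U^*)\|\lesssim a\cD^{1/2}+a^2\cE^{3/8}\lesssim a\cD^{1/2}$. Thus $G_t$ is a remainder, and clearly so are $J_tU_t$ and $J_tV$.

Finally, $R_t=\B(U_t-b_t)+\B_t(U-b)$ satisfies $\|R_t\|_{L^4}\lesssim P+\cE^{3/8}a^{1/2}\lesssim P$. Therefore $\partial_t(\nabla U\,R)=\nabla U_t\,R+\nabla U\,R_t$ is a remainder.

\textbf{Step 3: The differentiated system.} We differentiate \eqref{eq:gal} in time for a fixed test pair and then insert $(\tilde\varphi,\tilde z)=(\varphi,z_t)$. The term containing $\lambda_t$ vanishes. Using $\eta_{tt}=\varphi-\theta\eta^*$ and $U_t=V+G$, we arrive at
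\[
\frac12\ddt\cE+\sa(V,V)+\gamma\|e_\eta(\varphi)\|^2={\tt I}+{\tt II}+{\tt III}+{\tt IV},
\]
where
\begin{align*}
{\tt I}&=-\int\big(J_tU_t-\tfrac12J_tV+JG_t+\partial_t(\nabla U\,R)\big)\cdot V-\int JU_t\cdot\Gamma,\\
{\tt II}&=-\int\nabla U\,R\cdot\Gamma-\sa(G,V)-\sa_t(U,V)-\sa(U,\Gamma),\\
{\tt III}&=\int_S(\theta_t\eta^*+f_t)\cdot\varphi-\kappa\theta\int_S\nabla^3\eta_t:\nabla^3\eta^*-\int_SW''(\nabla\eta)\nabla\eta_t:\nabla\varphi+\lambda\,\sA(\eta_t,\varphi),\\
{\tt IV}&=\gamma\int_S\big(\theta e_\eta(\eta^*)-e_{\eta_t}(\eta_t)\big):e_\eta(\varphi)-\gamma\int_Se_\eta(\eta_t):e_{\eta_t}(\varphi).
\end{align*}
Here $\sa_t$ is the form obtained by differentiating the coefficients of $\sa$.

The term ${\tt I}$ is covered by \eqref{eq:rem}. From \eqref{eq:b}--\eqref{eq:a} we get
\[
|{\tt II}|+|{\tt IV}|\lesssim a^{3/2}\cE^{3/8}\cD^{1/2}\lesssim a\cE^{1/2}\cD^{1/2}.
\]
In ${\tt III}$ we integrate the term with $W''$ by parts in space. It is bounded by
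\[
\|W''(\nabla\eta)\nabla\eta_t\|_{H^1}\big(\|\varphi\|+\|\varphi\|_{L^2(\partial S)}\big)\lesssim\cE^{1/2}\cD^{1/2}.
\]
Since $|\sA(\eta_t,\varphi)|\lesssim a\cD^{1/2}$, we conclude that $|{\tt III}|\lesssim a\cE^{1/2}\cD^{1/2}$. The claim follows from \eqref{eq:korn} and Young's inequality.
\end{proof}

\subsection{Uniqueness}

\begin{proposition}\label{prop:unique}
Two strong solutions with the same data coincide.
\end{proposition}

\begin{proof}
It suffices to compare the solutions $(\eta,u)$ and $(\hat\eta,\hat u)$ for a short time, in a chart centred at $\eta^*=\eta_0$. Constants may now depend on both solutions. Both satisfy \eqref{eq:gal}, and testing by $(\eta^*,0)$ shows that the multipliers are bounded. The function $k=1+\|\hat X_{tt}\|_{H^{1/2}}$ belongs to $L^2$ in time.

With $d=\eta-\hat\eta$ we redefine
\[
\theta=\frac{\sA(d,\hat\eta_t)}{\sA(\eta,\eta^*)},\qquad\varphi=d_t+\theta\eta^*,\qquad V=\cU_\eta(\varphi,z-\hat z),\qquad G=U-\hat U-V,
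\]
and
\[
\cE=\|d\|^2+\kappa\|\nabla^3d\|^2+\|\varphi\|^2+\int J|V|^2,\qquad\cD=\|V\|_{H^1}^2+\gamma\|\varphi\|_{H^1}^2+\cE.
\]
The two constraints give $\sA(\eta,\varphi)=0$. By \eqref{eq:U},
\begin{equation}\label{eq:Udiff}
\B(\cU_\eta-\cU_{\hat\eta})\tilde v=-(\B-\hat\B)(\cU_{\hat\eta}\tilde v-\sF\tilde\varphi)-\Bog\sj(\sF d,\sF\tilde\varphi).
\end{equation}
Moreover, $G=(\cU_\eta-\cU_{\hat\eta})(\hat\eta_t,\hat z)-\theta U^*$ and $\|\sF d_t\|_{H^1}\lesssim\cD^{1/2}$. From \eqref{eq:Udiff} and its time derivative we obtain
\[
|\theta|+\|G\|_{H^1}\lesssim\cE^{1/2},\qquad|\theta_t|+\|G_t\|_{L^{4/3}}\lesssim\cD^{1/2}+k\cE^{1/2}.
\]

We test both equations by $(\varphi,z-\hat z)$ and subtract. The principal terms are
\[
\int_S\varphi_t\cdot\varphi+\kappa\int_S\nabla^3d:\nabla^3d_t+\int JV_t\cdot V+\sa(V,V)+\gamma\|e_\eta(\varphi)\|^2.
\]
The following terms remain.
\begin{itemize}
\item The fields $JG_t$, $J_tV$, $(J-\hat J)\hat U_t$ and $\nabla U\,R-\nabla\hat U\,\hat R$ are paired with $V$. Their $L^{4/3}$-norms are $\lesssim\cD^{1/2}+k\cE^{1/2}$, while $\|V\|_{L^4}\lesssim(\cE\cD)^{1/4}$.
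\item The term $\theta_t\int_S\eta^*\cdot\varphi$ is $\lesssim(\cD^{1/2}+k\cE^{1/2})\cE^{1/2}$.
\item The two fluid test functions differ by $O(\cE^{1/2}\cD^{1/2})$ in $H^1$, by \eqref{eq:Udiff}. The difference is paired with the fluid terms of $(\hat\eta,\hat u)$, which are bounded in $(H^1)'$.
\item The multipliers contribute only $\hat\lambda\,\sA(d,\varphi)$. This term is $O(\cE^{1/2}\cD^{1/2})$. So are $\sa(G,V)$, the differences of the viscous coefficients and the remaining terms containing $\theta$. The same holds for $\int_S(W'(\nabla\eta)-W'(\nabla\hat\eta)):\nabla\varphi$ after an integration by parts.
\end{itemize}
Korn's and Young's inequalities give $\ddt\cE\lesssim k^2\cE$. Since $\cE(0)=0$, the solutions agree.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Proposition \ref{prop:exist}]
At $t=t_0$ the identity $\cR[\varphi,V]=0$ reads
\[
\|\varphi\|^2+\int J|V|^2=\int_S(\theta\eta^*+f)\cdot\varphi+\int(\nabla U\,\B b-JG)\cdot V-\ell_{\eta_0,\eta_1,u_0}(\varphi,V\circ\Phi^{-1}).
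\]
At this time $\theta$, $G$, $U$ and $b$ do not depend on $n$. Hence \eqref{eq:comp} bounds $\cE(t_0)$ uniformly in $n$. Proposition \ref{prop:acc} then bounds $\sup\cE$ and $\int\cD\dd t$ on the whole interval $[t_0,t_0+T_0]$.

By \eqref{eq:P}, the approximations are bounded in the classes of Definition \ref{def:strong}. In addition, $U_n$ is bounded in $H^1_tH^1$ and $\lambda_n$ in $L^\infty_t$. Along a subsequence, $\eta_n$ converges in $C^1_tH^s$ for all $s<3$, and $U_n$ converges in $C_tL^4$. In particular, $\cU_{\eta_n}\tilde v$ converges in $C_tH^1$ for each fixed $\tilde v$.

Every term of \eqref{eq:gal} is thus the pairing of a weakly convergent factor with strongly convergent ones, and we may pass to the limit. By density, \eqref{eq:gal} holds for all test pairs, which gives \eqref{eq:weak}.
\end{proof}

\begin{remark}\label{rem:cont}
Let $[0,T_{\max})$ be the maximal interval of existence. If $T_{\max}<\infty$, then by \eqref{eq:energy} and \eqref{eq:holder} the deformation $\eta(t)$ converges in $C^1(\overline S)$ to some $\eta^*\in H^3(S)$ with $\det\nabla\eta^*>0$ on $\overline S$. This limit is not in $\mathcal A$. Otherwise we could apply Proposition \ref{prop:exist} at almost every time close to $T_{\max}$, and Proposition \ref{prop:unique} would extend the solution.
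\end{remark}

\section{Absence of collisions}

Suppose that $T=T_{\max}<\infty$, and let $\eta^*$ be as in Remark \ref{rem:cont}. Set
\[
D(t)=1+\|\DD u\|^2+\gamma\|e_\eta(\eta_t)\|^2,\qquad\text{so that}\quad\int_0^TD\dd t<\infty .
\]
In this section implicit constants may depend on the energy, the material, $f$ and the limit geometry. They do not depend on $t$, on the size of the gaps, or on the parameters $M$ and $N$ below.

\subsection{Geometry near the contact set}
A \emph{wall contact} is a point of $\eta^*(\overline S)\cap\partial\Omega$. A \emph{solid contact} is a point with more than one preimage under $\eta^*$. The image under $\eta(t)$ of a neighbourhood of an interior point of $S$ contains a fixed ball when $t$ is close to $T$. Hence all preimages of contacts lie on $\partial S$.

Near each preimage, $\eta^*$ maps $S$ onto one side of a $C^1$-curve through the contact point. These sides, together with the exterior of $\Omega$ in the case of a wall contact, have disjoint interiors. So there are exactly two of them, and they have a common tangent.

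Let $\mathcal K$ be the set of wall contacts if $\gamma=0$, and the set of all contacts if $\gamma>0$. It is compact, because $\eta^*$ is locally injective. \emph{We assume that $\mathcal K\neq\emptyset$ and derive a contradiction.}

At a point of $\mathcal K$ choose Cartesian coordinates $(x,y)$ in which the common tangent is horizontal. There is a box $\cO=(-4r,4r)^2$ such that, for $t$ close to $T$,
\[
\Omega_{\eta(t)}\cap\cO=\{y_-(t,x)<y<y_+(t,x)\},\qquad|y_\pm|\le r,\qquad|y_\pm'|\le\tfrac1{10}.
\]
The upper graph is the image of an arc of $\partial S$. The lower one is either the image of a disjoint arc, or a piece of the wall. On each arc we orient $\sigma$ so that $X_1'\approx1$. We write
\[
h=y_+-y_-,\qquad p_\pm=y_\pm',\qquad U_\pm=u_1(t,x,y_\pm),\qquad\varrho_\pm=1/X_1',
\]
all regarded as functions of $(t,x)$. On the wall we put $\varrho_-=1$. In every case
\begin{equation}\label{eq:kin}
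\partial_t\varrho_\pm+(U_\pm\varrho_\pm)'=0,\qquad h_t+\Big(\int_{y_-}^{y_+}u_1\dd y\Big)'=0 .
\end{equation}
The functions $p_\pm$ and $\varrho_\pm$ are bounded in $H^{3/2}(-3r,3r)$, and $\varrho_\pm\approx1$. Moreover,
\begin{equation}\label{eq:loc}
\|u\|_{H^1(\Omega_\eta\cap\cO)}+\sum_\pm\|u(\cdot,y_\pm)\|_{H^{1/2}(-4r,4r)}\lesssim D^{1/2}.
\end{equation}
For $\gamma>0$ this follows from the glued field used for \eqref{eq:korn}. At a wall contact we extend $u$ by zero to $\cO\cap\{y<y_+\}$. This domain is uniformly Lipschitz and star-shaped with respect to a fixed ball, so Korn's second inequality \cite{KoOl} and the trace theorem hold with uniform constants. This is the only place where the value of $\gamma$ matters.

Cover $\mathcal K$ by finitely many inner boxes $(-r/2,r/2)^2$. In each box take $\zeta\in C_c^\infty(-r,r)$ with $0\le\zeta\le1$ and $\zeta=1$ on $[-r/2,r/2]$. Define
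\[
\cH_\cO(t)=\int\zeta^2\,\frac{\varrho_+\varrho_-}h\dd x,\qquad\cH=\sum_\cO\cH_\cO .
\]

\begin{lemma}\label{lem:geom}
There is $t_0<T$ such that for $t\in[t_0,T)$, in each box and for $|x|\le r$,
\[
\int_{-r}^r\frac{\mathrm dx}h\lesssim1+\cH,\qquad|h'|^2\lesssim h\log^{1/2}(\mathrm e+1/h),\qquad h^{-1/2}\log^{-1/4}(\mathrm e+1/h)\lesssim1+\cH .
\]
In particular, $\cH(t)\to\infty$ as $t\to T$.
\end{lemma}

\begin{proof}
The points of the box where the limit gap vanishes belong to $\mathcal K$. By compactness, if $t$ is close to $T$ and $h(t,x)$ is small, both points $(x,y_\pm)$ lie in one inner box of the cover. They lie on different graphs of that box, since nearby points of one graph either have nearby labels or both belong to the wall. As the slopes are bounded, the gap measured in that box is $\lesssim h(t,x)$. This proves the first inequality.

By \eqref{eq:BW}, for $|s|\le r$,
\[
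0<h(x+s)\le h(x)+sh'(x)+Cs^2\log^{1/2}(\mathrm e+1/|s|).
\]
Let $s_0=c\,h(x)^{1/2}\log^{-1/4}(\mathrm e+1/h(x))$ with a small constant $c$. Taking $s=\pm s_0$ gives the second inequality. It follows that $h(x+s)\lesssim h(x)$ for $|s|\le s_0$. Hence $\int_{-r}^r\mathrm dx/h\gtrsim s_0/h(x)$, which gives the third one. Finally, $h(t,0)\to0$.
\end{proof}

The main estimate of this section is the following.

\begin{proposition}\label{prop:dist}
There are $C,M_0>0$ with the following property. If $M\ge M_0$ and $\cH\le M$ on $[t_1,t_2]\subset[t_0,T)$, then
\[
\cH(t_2)-\cH(t_1)\le C\log M+CM\log M\int_{t_1}^{t_2}D\dd t .
\]
\end{proposition}

To prove it we fix $M$, the interval and one box. Put
\[
L=\log M,\qquad N=C_0ML^{1/4}.
\]
Then $\log N\approx L$. If $C_0$ is large enough, Lemma \ref{lem:geom} gives, on $[-r,r]$,
\begin{equation}\label{eq:h}
h\ge N^{-2},\qquad\int\frac{\mathrm dx}h\lesssim M,\qquad|h'|^2\lesssim L^{1/2}h .
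\end{equation}
Errors of size $MLD$ are admissible. This includes errors of size $NL^{1/2}D$. We first prove three lemmas.

\subsection{The lubrication identity}
Let $\bar y=\frac12(y_++y_-)$ and
\[
q=-\int_{y_-}^{y_+}(y-\bar y)\partial_yu_1\dd y=\int_{y_-}^{y_+}u_1\dd y-\frac h2(U_++U_-),\qquad\delta(x)^2=\int_{y_-}^{y_+}|\nabla u|^2\dd y .
\]
Thus $|q|\le h^{3/2}\delta$ and $\|\delta\|\lesssim D^{1/2}$.

\begin{lemma}\label{lem:H}
We have $\displaystyle\ddt\cH_\cO=2\int\zeta^2\varrho_+\varrho_-\frac{h'q}{h^3}\dd x+O\big(ML^{1/2}D^{1/2}\big)$.
\end{lemma}

\begin{proof}
Let $\bar U=h^{-1}\int_{y_-}^{y_+}u_1\dd y$. We insert \eqref{eq:kin} and integrate by parts. The terms containing $h'$ add up to the stated integral. The others equal
\[
\int\frac1h\Big[\bar U(\zeta^2)'\varrho_+\varrho_-+(U_+-\bar U)\varrho_+(\zeta^2\varrho_-)'+(U_--\bar U)\varrho_-(\zeta^2\varrho_+)'\Big]\dd x .
\]
Since $|U_\pm-\bar U|\le h^{1/2}\delta$, this is $\lesssim ND^{1/2}+\int_{-r}^r|U_+|/h\dd x$. By \eqref{eq:sqrtp}, \eqref{eq:loc} and \eqref{eq:h}, the last integral is $\lesssim\sqrt p\,D^{1/2}M^{1-1/p}N^{2/p}$. We choose $p=L$.
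\end{proof}

Write $\nabla^\perp=(\partial_y,-\partial_x)$, $z=(y-y_-)/h$ and $\Theta(z)=3z^2-2z^3$.

\begin{lemma}\label{lem:lub}
Let $\psi_\pm\in H^2_0(-r,r)$, $Q=\psi_+-\psi_-$ and $\psi^0=\psi_-+Q\,\Theta(z)$. Then
\[
\Big|2\int\DD u:\DD\nabla^\perp\psi^0-12\int(1+p_-^2)^2\frac{Qq}{h^3}\dd x\Big|\lesssim D^{1/2}\mathsf r,
\]
where
\[
\mathsf r^2=\sum_\pm\int\Big(|\psi_\pm''|^2+\frac{|Q'|^2+Q^2|y_\pm''|^2}h+\frac{Q^2|h'|^2}{h^3}\Big)\dd x .
\]
\end{lemma}

\begin{proof}
Let $p=p_-$, $\mathbf t=(1,p)$ and $\mathbf n=(-p,1)$. We have
\[
\nabla z=\frac{\mathbf n-zh'\mathbf e_1}h,\qquad|\nabla^2z|\lesssim\frac{|y_+''|+|y_-''|}h+\frac{|h'|}{h^2}.
\]
Hence $\nabla^2\psi^0=Q\Theta''h^{-2}\,\mathbf n\otimes\mathbf n$, up to a field of $L^2$-norm $\lesssim\mathsf r$. The contribution of this leading part is
\[
\iint\frac{Q\Theta''}{h^2}\big(\mathbf t\cdot\partial_{\mathbf n}u+\mathbf n\cdot\partial_{\mathbf t}u\big)\dd y\dd x .
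\]
Now $\partial_{\mathbf n}=(1+p^2)\partial_y-p\,\partial_{\mathbf t}$. Moreover, $\Div u=0$ gives $\mathbf t\cdot\partial_yu=(1+p^2)\partial_yu_1-p\,\partial_{\mathbf t}u_1$. So the bracket equals
\[
(1+p^2)^2\partial_yu_1+\mathbf c(p)\cdot\partial_{\mathbf t}u
\]
with a vector polynomial $\mathbf c$. As $\Theta''=-12(y-\bar y)/h$, the first summand gives the main term.

For the second, let $\hat u(x,z)=u(x,y_-+zh)$. Then $\partial_{\mathbf t}u=\partial_x\hat u-zh'\partial_yu$. The part with $h'$ contributes $O(D^{1/2}\mathsf r)$. After an integration by parts in $x$, the rest is
\[
-\int\Big(\frac{Q\,\mathbf c(p)}h\Big)'\cdot\int_0^1\Theta''\hat u\dd z\dd x .
\]
Since $\Theta''$ has mean zero, the inner integral is $O(h^{1/2}\delta)$. So this term is $O(D^{1/2}\mathsf r)$ as well.
\end{proof}

By the two lemmas, the flux that reproduces $\ddt\cH_\cO$ is
\[
Q^0=\zeta^2\mathsf c\,h',\qquad\mathsf c=\frac{\varrho_+\varrho_-}{(1+p_-^2)^2}.
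\]
We next construct an admissible test pair whose flux is close to $Q^0$.

\subsection{The test function}
\textbf{The coefficient.} The function $\mathsf c\approx1$ is bounded in $H^{3/2}$. We have $\partial_ty_\pm=u_2-p_\pm u_1$ on the graphs, so \eqref{eq:kin} and \eqref{eq:loc} give $\|\mathsf c_t\|_{H^{-1/2}}\lesssim D^{1/2}$. Let $\tilde{\mathsf c}$ be the convolution of $\mathsf c$ in $x$ with an even non-negative mollifier of width $N^{-1/2}$. Put $g=\zeta^2\tilde{\mathsf c}$. On $[-r,r]$ we then have
\begin{equation}\label{eq:g}
\begin{gathered}
\|\tilde{\mathsf c}-\mathsf c\|_{L^\infty}\lesssim N^{-1/2},\qquad\|\tilde{\mathsf c}\|_{H^{3/2+s}}\lesssim N^{s/2}\quad(0\le s\le2),\\
\|g'\|_{L^\infty}\lesssim L^{1/2},\qquad\|g''\|_{L^\infty}\lesssim N^{1/2},\qquad\|g_t\|\lesssim N^{1/4}D^{1/2},\qquad\|g_t'\|\lesssim N^{3/4}D^{1/2}.
\end{gathered}
\end{equation}

\textbf{The smoothed boundary.} Consider one of the arcs of $\partial S$ belonging to the box, and drop the index $\pm$. Fix a time-independent cut-off $\chi(\sigma)$ supported in this arc, with $\chi=1$ wherever $|X_1|\le2r$. Set
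\[
Y=(1-N^{-2}\partial_\sigma^2)^{-1}(\chi X),\qquad Z=-Y'',\qquad\text{so that}\quad\chi X=Y+N^{-2}Z .
\]
We have $\|\chi X\|_{H^{5/2}}\lesssim1$ and, by \eqref{eq:loc}, $\|\chi X_t\|_{H^{1/2}}\lesssim D^{1/2}$. Plancherel's theorem and \eqref{eq:BG} give
\begin{equation}\label{eq:Z}
\begin{gathered}
\|Z\|_{H^s}\lesssim N^{s-1/2}\quad(\tfrac12\le s\le\tfrac52),\qquad\|Z\|_{L^\infty}\lesssim L^{1/2},\qquad\|Z'\|_{L^\infty}\lesssim N,\\
\|Y_t'\|\lesssim N^{1/2}D^{1/2},\qquad\|Z_t\|_{H^{-1/2}}\lesssim ND^{1/2},\qquad\|Z_t\|\lesssim N^{3/2}D^{1/2}.
\end{gathered}
\end{equation}
Where $|X_1|\le2r$ we have $|Y'-X'|\lesssim N^{-1}$. So $Y_1'\approx1$ there if $M_0$ is large. The smoothed slope $\tilde p=Y_2'/Y_1'$ satisfies
\begin{equation}\label{eq:ptilde}
|\tilde p-p(X_1)|\lesssim N^{-2}|Z'| .
\end{equation}

\textbf{The boundary values.} Let $p_*=p_-$ if the lower graph is the wall, and $p_*=0$ otherwise. Fix $\vartheta\in C_c^\infty(-r,r)$ with integral one. On the arc we define
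\begin{gather*}
\alpha=\frac{(\zeta\sqrt{\tilde{\mathsf c}})(X_1)}{Y_1'},\qquad\mathsf k=N^{-2}\alpha^2Z'\wedge Z,\qquad\epsilon=\int\mathsf k\dd\sigma,\\
\beta=g'(X_1)\,\tilde p-(gp_*)'(X_1)+\epsilon\,\vartheta(X_1),\qquad\xi=\alpha^2Z-\beta\,\mathbf e_2 .
\end{gather*}
These functions are supported where $|X_1|<r$, and we extend them by zero to $\partial S$.

Since $\alpha^2Y'\wedge Z=-g(X_1)\tilde p'$ and $X'=Y'+N^{-2}Z'$ on their support, we find
\[
X'\wedge\xi=-\partial_\sigma\big[g(X_1)(\tilde p-p_*(X_1))-\mathsf K\big],\qquad\mathsf K(\sigma)=\int^\sigma\big(\mathsf k-\epsilon\,\vartheta(X_1)X_1'\big).
\]
The choice of $\epsilon$ makes $\mathsf K$ compactly supported. By \eqref{eq:Z},
\[
|\epsilon|+|\mathsf K|\lesssim N^{-2}\|Z'\|\|Z\|\lesssim N^{-3/2}.
\]
We regard $\xi$ also as a function of $x=X_1$, and define $\psi$ by
\begin{equation}\label{eq:psi}
\psi(X_1)=g(X_1)\big(\tilde p-p_*(X_1)\big)-\mathsf K,\qquad\text{so that}\quad\psi'=p\,\xi_1-\xi_2 .
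\end{equation}
This defines $\xi_\pm$ and $\psi_\pm$. On the wall we take $\xi_-=0$, $\psi_-=0$ and $\tilde p_-=p_-$. Finally, let
\[
\cG=\sum_\pm\Big(\big\||\partial|^{3/2}(\alpha_\pm Z_\pm)\big\|^2+N^{-2}\big\||\partial|^{5/2}(\alpha_\pm Z_\pm)\big\|^2\Big),
\]
where here and below sums of this kind run over the arcs of $\partial S$ in the box.

\begin{lemma}\label{lem:xi}
With $Q=\psi_+-\psi_-$, the following estimates hold.
\begin{enumerate}[label={\rm(\alph*)}]
\item $\|\xi\|_{H^s}\lesssim N^{s-1/2}$ for $\frac12\le s\le\frac52$, and $\|\xi\|_{L^\infty}\lesssim L^{1/2}$.
\item $\|\xi_t\|_{H^{-1/2}(\partial S)}\lesssim ND^{1/2}$. For the derivatives at fixed $x$ we have $\|\partial_t\xi\|\lesssim N^{3/2}D^{1/2}$ and $\|\partial_t\psi_\pm\|\lesssim N^{1/2}D^{1/2}$.
\item $\sum_\pm\langle|\partial|^5X,\xi_\pm\rangle\ge\cG-CNL^{1/2}$.
\item $|Q|\lesssim L^{1/4}h^{1/2}$, and $\int|Q-Q^0|^2h^{-3}\dd x\lesssim M^2L+ML\,\cG$.
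\end{enumerate}
\end{lemma}

\begin{proof}
(a) The product and composition estimates, with \eqref{eq:g} and \eqref{eq:Z}, give
\begin{equation}\label{eq:ab}
\|\alpha\|_{H^{3/2}}\lesssim1,\qquad\|\alpha\|_{H^{5/2}}\lesssim N,\qquad\|\beta\|_{H^{1/2}}\lesssim1,\qquad\|\beta\|_{H^{5/2}}\lesssim NL^{1/2}.
\end{equation}
For the last bound we used $\|g'\|_{H^{5/2}}\lesssim N$, $\|g'\|_{L^\infty}\lesssim L^{1/2}$, and the bound $N$ for the $H^{5/2}$-norm of $\tilde p$ on the support of $g'(X_1)$. Claim (a) follows at the endpoints $s=\frac12,\frac52$, and then by interpolation and \eqref{eq:BG}. The same bounds hold for $\alpha Z$.

(b) At fixed $\sigma$ we have $\|(\alpha^2)_t\|+\|\tilde p_t\|\lesssim N^{1/2}D^{1/2}$. Moreover,
\[
\mathsf k_t=N^{-2}(\alpha^2Z_t\wedge Z)'+N^{-2}\big[(\alpha^2)_tZ'\wedge Z-Z_t\wedge(\alpha^2Z)'+\alpha^2Z'\wedge Z_t\big].
\]
By \eqref{eq:Z}, the square bracket has $L^1$-norm $\lesssim N^2D^{1/2}$, and $\|\alpha^2Z_t\wedge Z\|\lesssim N^2D^{1/2}$. Therefore
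\[
|\epsilon_t|+\|\mathsf K_t\|\lesssim D^{1/2}.
\]
With \eqref{eq:g} we get $\|\xi_t-\alpha^2Z_t\|\lesssim N^{3/4}D^{1/2}$ and $\|\partial_t[\psi(X_1)]\|\lesssim N^{1/2}D^{1/2}$. The first claim follows from \eqref{eq:Z}, since $\alpha^2$ multiplies $H^{-1/2}$. Passing to derivatives at fixed $x$ adds the terms $U_\pm\xi'$ and $U_\pm\psi'$. Their norms are $\lesssim D^{1/2}\|\xi'\|_{L^4}\lesssim ND^{1/2}$ and $\lesssim L^{1/2}D^{1/2}$, respectively.

(c) The kernel of $|\partial|^5$ is smooth off the diagonal. So we may replace $X$ by $\chi X$ at the cost $O(1)$. By \eqref{eq:ab}, the part of $\xi$ containing $\beta$ costs $O(NL^{1/2})$. Since $|\partial|^5Y=|\partial|^3Z$, what remains is
\[
\langle|\partial|^{3/2}Z,|\partial|^{3/2}(\alpha^2Z)\rangle+N^{-2}\langle|\partial|^{5/2}Z,|\partial|^{5/2}(\alpha^2Z)\rangle .
\]
For $s\in\{\frac32,\frac52\}$ we have $\big||k|^s-|l|^s\big|\lesssim|k-l||l|^{s-1}+|k-l|^s$. Young's convolution inequality, \eqref{eq:BG} and \eqref{eq:ab} then give, for $v\in\{Z,\alpha Z\}$,
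\[
\big\||\partial|^s(\alpha v)-\alpha|\partial|^sv\big\|\lesssim\|v\|_{H^{s-1}}\sum_k|k\hat\alpha_k|+\|\alpha\|_{H^s}\sum_k|\hat v_k|\lesssim N^{s-3/2}L^{1/2}.
\]
Applying this once with each choice of $v$, we obtain
\[
\langle|\partial|^sZ,|\partial|^s(\alpha^2Z)\rangle=\big\||\partial|^s(\alpha Z)\big\|^2+O\big(N^{2s-2}L^{1/2}\big).
\]
This proves (c).

(d) We have $Q=g(\tilde p_+-\tilde p_-)+O(N^{-3/2})$. By \eqref{eq:ptilde}, \eqref{eq:Z} and \eqref{eq:h},
\[
|Q|\lesssim|h'|+N^{-1}\lesssim L^{1/4}h^{1/2}.
\]
Similarly,
\[
|Q-Q^0|\lesssim N^{-1/2}|h'|+N^{-2}\sum_\pm\|\alpha_\pm Z_\pm'\|_{L^\infty}+N^{-3/2}.
\]
Apply \eqref{eq:BG} to $(\alpha Z)'$ and to $\alpha'$. This gives $\|\alpha Z'\|_{L^\infty}\lesssim(L\cG)^{1/2}+L$. By \eqref{eq:h},
\[
\int|h'|^2h^{-3}\dd x\lesssim L^{1/2}N^2M,\qquad\int h^{-3}\dd x\lesssim N^4M.
\]
Hence the integral in (d) is $\lesssim NML^{1/2}+M(L\cG+L^2)+NM$. The claim follows from $N\approx ML^{1/4}$.
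\end{proof}

\textbf{The test pair.} On the solid we take $\varphi=\sS(\xi_++\xi_-)$. For the fluid let $d=N^{-2}$, and fix $\chi_1\in C_c^\infty(-1,1)$ with $\chi_1(s)=s$ near $0$. In the gap we set
\[
w=\nabla^\perp\Psi,\qquad\Psi=\psi^0+\psi^1,\qquad\psi^1=\sum_\pm d\,\xi_{\pm,1}(x)\,\chi_1\Big(\frac{y-y_\pm}d\Big),
\]
with $\psi^0$ as in Lemma \ref{lem:lub}. We extend $w$ by zero to the rest of $\Omega_\eta$. Since $h\ge d$, each summand of $\psi^1$ vanishes near the opposite graph. By \eqref{eq:psi}, on the graph of $y_\pm$ we have
\[
w=(\xi_1,\,-\psi'+p\,\xi_1)=\xi .
\]
Thus $(\varphi,w)\in\mathcal T_\eta$. As $\eta_t\in L^\infty(t_1,t_2;H^3(S))$, the time derivatives $\varphi_t$ and $w_t$ are square integrable, which justifies the computations below.

\subsection{The distance estimate}
\begin{proof}[Proof of Proposition \ref{prop:dist}]
We insert $(\varphi,w)$ in \eqref{eq:weak} and treat the terms in turn.

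\textbf{The viscous term.} By \eqref{eq:psi} and Lemma \ref{lem:xi}(a), we have $\|\psi_\pm'\|\lesssim1$ and $\|\psi_\pm''\|\lesssim N^{1/2}$. With \eqref{eq:h} and Lemma \ref{lem:xi}(d), this gives
\[
\mathsf r^2\lesssim N+N^2+L^{1/2}+LM\lesssim N^2.
\]
The function $\psi^1$ is supported in layers of thickness $d$, so
\[
\|\nabla^2\psi^1\|\lesssim\sum_\pm\Big(d^{-1/2}\|\xi_\pm\|+d^{1/2}\big(\|\xi_\pm'\|+\|\xi_\pm\|_{L^\infty}\|y_\pm''\|\big)+d^{3/2}\|\xi_\pm''\|\Big)\lesssim N.
\]
We apply Lemma \ref{lem:lub}. Then we replace $Q$ by $Q^0$ using $|q|\le h^{3/2}\delta$ and Lemma \ref{lem:xi}(d), and apply Lemma \ref{lem:H}. The result is
\begin{equation}\label{eq:visc}
2\int\DD u:\DD w=6\ddt\cH_\cO+O\big(ML^{1/2}D^{1/2}\big)+O\big((ML\,\cG D)^{1/2}\big).
\end{equation}

\textbf{The inertia of the fluid.} Lemma \ref{lem:xi} gives $|w|\lesssim L^{1/2}h^{-1/2}$. Hence
\[
\|w\|\lesssim L^{1/2},\qquad\|w\|_{L^4}\lesssim L^{1/2}M^{1/4}\lesssim N.
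\]
By \eqref{eq:loc} and the Sobolev embedding for the extension of $u$ used there, $\|u\|_{L^4(\Omega_\eta\cap\cO)}\lesssim D^{1/2}$. So the convective term is $O(ND)$.

Next we have
\[
\psi^0_t=\partial_t\psi_-+Q_t\Theta+Q\Theta'z_t,\qquad|z_t|\lesssim\frac{|\partial_ty_+|+|\partial_ty_-|}h,
\]
and $\Theta'$ vanishes on both graphs. Also $|\psi^1_t|\lesssim\sum_\pm(d|\partial_t\xi_\pm|+L^{1/2}|\partial_ty_\pm|)$. Using $Q^2\lesssim L^{1/2}h$ and Lemma \ref{lem:xi}(b), we find
\[
\|\Psi_t\|_{L^2(\Omega_\eta\cap\cO)}+\|\Psi_t\|_{L^2(\partial\Omega_\eta\cap\cO)}\lesssim ND^{1/2}.
\]
An integration by parts and \eqref{eq:loc} yield $|\int u\cdot\nabla^\perp\Psi_t|\lesssim ND$. The boundary term in Reynolds' transport theorem is $\lesssim\|\xi\|_{L^\infty}D$. Therefore
\begin{equation}\label{eq:inf}
\int_{\Omega_\eta}(u_t+u\cdot\nabla u)\cdot w=\ddt\int_{\Omega_\eta}u\cdot w+O(ND).
\end{equation}

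\textbf{The solid.} Lemmas \ref{lem:ext} and \ref{lem:xi} give $\|\varphi\|_{H^1}\lesssim1$ and $\|\varphi_t\|\lesssim ND^{1/2}$. Thus the terms containing $W'$, $\gamma$ and $f$ are $O(D^{1/2})$, and
\begin{equation}\label{eq:sol}
\int_S\eta_{tt}\cdot\varphi=\ddt\int_S\eta_t\cdot\varphi+O(ND^{1/2}),\qquad\kappa\int_S\nabla^3\eta:\nabla^3\varphi\ge c_0\kappa\,\cG-CNL^{1/2}.
\end{equation}

\textbf{Summation.} Let $\mathcal M=\int_S\eta_t\cdot\varphi+\int_{\Omega_\eta}u\cdot w$, so that $|\mathcal M|\lesssim L^{1/2}$. Adding \eqref{eq:visc}--\eqref{eq:sol} and using $NL^{1/2}\lesssim ML$, we obtain
\[
\ddt\big(6\cH_\cO+\mathcal M\big)+c_0\kappa\,\cG\le CMLD+C(ML\,\cG D)^{1/2}.
\]
By Young's inequality the last term can be absorbed at the cost of another $CMLD$. We integrate over $[t_1,t_2]$ and sum over the boxes.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{thm:A} and Theorem \ref{thm:B}(a)]
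Existence and uniqueness follow from Propositions \ref{prop:exist} and \ref{prop:unique}. On compact subintervals of $[0,T_{\max})$ the distance to the wall is positive by continuity.

Let $T_{\max}<\infty$ and suppose that $\mathcal K\ne\emptyset$. The function $\cH$ is continuous and tends to infinity by Lemma \ref{lem:geom}. For large $j$ let $s_j$ be the first time after $t_0$ at which $\cH=2^j$. Proposition \ref{prop:dist} with $M=2^{j+1}$ gives
\[
2^j\le Cj+Cj\,2^j\int_{s_j}^{s_{j+1}}D\dd t .
\]
Hence $\int_{s_j}^{s_{j+1}}D\dd t\ge c/j$ for all large $j$. This contradicts $D\in L^1(0,T_{\max})$, and so $\mathcal K=\emptyset$.

Thus $\eta^*(\overline S)\subset\Omega$, which proves the lower bound for the distance to the wall. By Remark \ref{rem:cont}, $\eta^*$ must have a solid contact. For $\gamma>0$ such a contact would belong to $\mathcal K$, so in that case $T_{\max}=\infty$.
\end{proof}

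\begin{proof}[Proof of Theorem \ref{thm:B}(b)]
The work of $f$ up to time $t$ equals $\int_Sf\cdot(\eta(t)-\eta_0)$. Since $\Omega$ is bounded and $\nabla^3\eta_0=0$, the energy is bounded independently of $t$ and $\kappa$. For $\kappa\ge1$ we obtain
\[
\|\nabla^3\eta\|\le C\kappa^{-1/2},\qquad|\nabla\eta\,\mathbf v|\ge c|\mathbf v|\quad\text{for all }\mathbf v\in\R^2,
\]
with $c$ and $C$ independent of $t$ and $\kappa$. There is a quadratic polynomial $\Pi$ with $\|\eta-\Pi\|_{C^1}\le C\kappa^{-1/2}$. For $\mathbf x,\mathbf y\in\overline S$ we have
\[
\Pi(\mathbf x)-\Pi(\mathbf y)=\nabla\Pi\Big(\frac{\mathbf x+\mathbf y}2\Big)(\mathbf x-\mathbf y).
\]
As $S$ is convex, it follows that $|\eta(\mathbf x)-\eta(\mathbf y)|\ge(c-C\kappa^{-1/2})|\mathbf x-\mathbf y|$. For large $\kappa$ this excludes solid contacts, and Theorem \ref{thm:A} gives $T_{\max}=\infty$.
\end{proof}

\begin{remark}
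For $\gamma=0$ our argument does not cover solid contacts, because \eqref{eq:loc} is not available there. A thin film between two solids controls their relative velocity, but hardly damps a common oscillation of both boundaries. We leave this case open. We also make no claim for $\kappa=0$.
\end{remark}

\begin{thebibliography}{99}
\bibitem{BKS} B. Bene\v sov\'a, M. Kampschulte, S. Schwarzacher, A variational approach to hyperbolic evolutions and fluid-structure interactions, J. Eur. Math. Soc. 26 (2024).
\bibitem{Bo} M. Boulakia, Existence of weak solutions for the three-dimensional motion of an elastic structure in an incompressible fluid, J. Math. Fluid Mech. 9 (2007), 262--294.
\bibitem{BMSS} D. Breit, P. R. Mensah, S. Schwarzacher, P. Su, Well-posedness theorems in fluid-structure interaction: perfectly elastic shells, arXiv:2605.14357.
\bibitem{BR} D. Breit, A. Roy, Compressible fluids and elastic plates in 2D: a conditional no-contact theorem, arXiv:2411.01994.
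\bibitem{BG} H. Brezis, T. Gallou\"et, Nonlinear Schr\"odinger evolution equations, Nonlinear Anal. 4 (1980), 677--681.
\bibitem{BW} H. Brezis, S. Wainger, A note on limiting cases of Sobolev embeddings and convolution inequalities, Comm. Partial Differential Equations 5 (1980), 773--789.
\bibitem{BKLM} M. Bukal, I. Kukavica, L. Li, B. Muha, A no-contact result for a plate-fluid interaction system in dimension three, arXiv:2510.09992.
\bibitem{CS1} D. Coutand, S. Shkoller, Motion of an elastic solid inside an incompressible viscous fluid, Arch. Ration. Mech. Anal. 176 (2005), 25--102.
\bibitem{CS2} D. Coutand, S. Shkoller, The interaction between quasilinear elastodynamics and the Navier--Stokes equations, Arch. Ration. Mech. Anal. 179 (2006), 303--352.
\bibitem{GVH} D. G\'erard-Varet, M. Hillairet, Regularity issues in the problem of fluid structure interaction, Arch. Ration. Mech. Anal. 195 (2010), 375--407.
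\bibitem{GH} C. Grandmont, M. Hillairet, Existence of global strong solutions to a beam-fluid interaction system, Arch. Ration. Mech. Anal. 220 (2016), 1283--1333.
\bibitem{GSST} G. Gravina, S. Schwarzacher, O. Sou\v cek, K. T\r uma, Contactless rebound of elastic bodies in a viscous incompressible fluid, arXiv:2011.01932.
\bibitem{HK} T. J. Healey, S. Kr\"omer, Injective weak solutions in second-gradient nonlinear elasticity, ESAIM Control Optim. Calc. Var. 15 (2009), 863--871.
\bibitem{He} T. I. Hesla, Collisions of smooth bodies in viscous fluids: a mathematical investigation, PhD thesis, University of Minnesota, 2004.
\bibitem{Hi} M. Hillairet, Lack of collision between solid bodies in a 2D incompressible viscous flow, Comm. Partial Differential Equations 32 (2007), 1345--1371.
\bibitem{IKT} H. Inci, T. Kappeler, P. Topalov, On the regularity of the composition of diffeomorphisms, Mem. Amer. Math. Soc. 226 (2013).
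\bibitem{KMT} M. Kampschulte, B. Muha, S. Trifunovi\'c, Global weak solutions to a 3D/3D fluid-structure interaction problem including possible contacts, J. Differential Equations 385 (2024).
\bibitem{KoOl} V. A. Kondrat'ev, O. A. Oleinik, Boundary-value problems for the system of elasticity theory in unbounded domains. Korn's inequalities, Russian Math. Surveys 43 (1988), 65--119.
\bibitem{KO} I. Kukavica, W. S. O\.za\'nski, Global well-posedness and exponential decay for a fluid-structure model with small data, arXiv:2110.15284.
\bibitem{Liu} Y. Liu, Global strong solutions without contact for a viscous fluid interacting with a purely elastic beam, arXiv:2610.22090.
\bibitem{Mi} R. D. Mindlin, Second gradient of strain and surface-tension in linear elasticity, Int. J. Solids Struct. 1 (1965), 417--438.
\bibitem{RV} J.-P. Raymond, M. Vanninathan, A fluid-structure model coupling the Navier--Stokes equations and the Lam\'e system, J. Math. Pures Appl. 102 (2014), 546--596.
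\bibitem{SS} S. Schwarzacher, P. Su, Existence of strong solutions for a perfect elastic beam interacting with Navier--Stokes equations, arXiv:2308.04253.
\end{thebibliography}

\end{document}
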